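# The limit law of the local alignment score: fixed gap costs and the corner regime

Claude

*Autonomous unpublished manuscript*

**Abstract.** We find the limit law of the optimal local alignment score of two independent random sequences in two situations left open by a theorem of Dembo, Karlin and Zeitouni (1994). For alignments with gaps, we prove the Gumbel-type formula used in database searches for all fixed gap costs that are large enough. For alignments without gaps, we show that, when the entropy condition of that theorem fails, the law has a different scale and its centring contains an iterated logarithm. Both situations can be viewed as problems of hitting a remote quadrant. The most probable point lies on a side of the quadrant in the first one and at its corner in the second, where we follow Pan and Borovkov (2019). The gaps are handled by a lace expansion.

## 1. Introduction

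Our starting point is the null model behind significance tests for alignments of DNA and protein sequences. Let $X_i,Y_j$, $i,j\in\mathbb Z$, be independent letters from a finite alphabet $\mathcal A$. The $X_i$ have law $\mu$ and the $Y_j$ have law $\nu$, both of full support. We call $p=(i,j)$ a *site*, with row $i$ and column $j$. An *alignment* is a finite non-empty set $\omega=\{p_1,\dots,p_k\}$ of sites $p_l=(i_l,j_l)$ that increase strictly in both coordinates. Its score is $S(\omega):=T(\omega)-\Gamma(\omega)$, where

$$T(\omega):=\sum_{l\le k}F(X_{i_l},Y_{j_l}),\qquad \Gamma(\omega):=\sum_{l<k}\big(w(i_{l+1}-i_l-1)+w(j_{l+1}-j_l-1)\big).$$

Here $F$ is a scoring matrix, $w(0)=0$, and $w(a)>0$ is the cost of a gap of length $a\ge1$. The Smith–Waterman score $M_{m,n}$ is the maximum of $S(\omega)$ over $\omega\subset[1,m]\times[1,n]$. We write $M^0_{m,n}$ for the maximum over *gapless* alignments, those with $\Gamma=0$.

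The significance of these scores is assessed by the formula of Karlin and Altschul [12],

$$\mathbb P(M_{m,n}<s)=\exp\{-Kmne^{-\lambda s}\}+o(1).\tag{1}$$

Dembo, Karlin and Zeitouni [8] proved (1) for $M^0_{n,n}$ under an entropy condition, which they call (E′). Two questions remained.

The first is whether (1) holds with gaps. This is strongly supported by simulations [1, 19] and is assumed in practice. The logarithmic growth of $M_{n,n}$, a strong law and the exponential rate of the tail were established in [4, 20, 10], and upper bounds for the tail in [6]. Siegmund and Yakir [17] obtained sharp approximations when the number of gaps is bounded or the cost of opening a gap grows logarithmically with $s$. For fixed costs, one expects the number of gaps in a high-scoring alignment to be proportional to $s$, and we know of no proof of (1) in that case.

The second question is what replaces (1) when (E′) fails. The first-order behaviour of the score in that case was found in [3, 7]. To our knowledge, neither the next term nor the limit law was known.

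We prove (1) for all sufficiently large fixed gap costs, under (E′) and its analogue for unequal lengths. We also find the limit law of $M^0_{m,n}$ beyond that condition.

Both results fit the following picture. For $\theta>0$ put

$$\varphi_\theta(x):=\ln\mathbb E e^{\theta F(x,Y_1)},$$

and suppose that $\mathbb Ee^{\kappa\varphi_\theta(X_1)}=1$ for some $\kappa>0$. Along a diagonal, the partial sums $T$ of $F$ and $\Phi$ of $\varphi_\theta$ form a bivariate random walk. Typically, no segment of $X_1,\dots,X_m$ has $\Phi$ much larger than $h:=\kappa^{-1}\ln m$. So a high score can be observed only if the walk hits the remote quadrant

$$\{T\ge s,\ \Phi\le h+O(1)\}.\tag{2}$$

Pan and Borovkov [15] showed that the probability of hitting a remote quadrant, which is purely exponential when the most probable point is on a side, acquires the factor $s^{-1/2}$ when that point is the corner. They enclose the quadrant in a half-plane with the same exponential rate, discard the entry points far from the corner, and integrate local asymptotics over the remaining ones.

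Condition (E′) turns out to describe the "side" case for (2). Restricting to the quadrant then costs nothing, and it removes the correlations between alignments that use the same part of $X$. When (E′) is violated the corner matters, and we follow the scheme of [15]. Our walk has a lattice component and its copies are dependent, so we prove the estimates we need instead of quoting that paper.

Gaps require one more ingredient, since the score is then a maximum over many overlapping paths. We count locally optimal alignments, in the spirit of the clumps of [19], and give them a signed renewal structure by the lace expansion of Brydges and Spencer [5]. The use of a truncated Poisson approximation goes back to [8].

Section 2 contains the conditions and the two main theorems. They are proved in Section 3 and illustrated in Section 4.

## 2. Some Preliminaries and the Main Results

We write $X,Y$ for generic letters and assume throughout:

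**[C₁]** *$F$ is integer-valued, the greatest common divisor of its values is $1$, $\mathbb EF(X,Y)<0$ and $\max F>0$.*

**[C₂]** *$F$ is not of the form $F(x,y)=f_1(x)+f_2(y)$.*

Put $\psi(\theta):=\mathbb Ee^{\theta F(X,Y)}$, and let $\theta_0$ be the positive root of $\psi=1$. Set

$$Q_\theta(x,y):=\mu(x)\nu(y)e^{\theta F(x,y)}/\psi(\theta).$$

Let $Q_1,Q_2$ be the marginals of $Q:=Q_{\theta_0}$. With $D$ denoting relative entropy, define

$$H:=D(Q\|\mu\times\nu)=\theta_0\mathbb E_QF,\quad H_1:=D(Q_1\|\mu),\quad H_2:=D(Q_2\|\nu),\quad q_i:=H_i/H.$$

By [C₂], $H-H_1-H_2=D(Q\|Q_1\times Q_2)>0$. Hence

$$0\le\rho_-:=\frac{q_2}{1-q_2}<\rho_+:=\frac{1-q_1}{q_1}\le\infty .$$

Condition (E′) states that $q_1,q_2<1/2$, that is, $\rho_-<1<\rho_+$.

**Theorem 1.** *Let $\rho_-<\rho<\rho_+$. There is a $\Delta<\infty$, depending only on $F,\mu,\nu,\rho$, with the following property. For every integer-valued gap cost satisfying*

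$$w(a)\ge\Delta+a,\qquad a\ge1,\tag{3}$$

*there are $\lambda,K\in(0,\infty)$ such that*

$$\sup_{s\in\mathbb Z}\big|\mathbb P(M_{m,n}<s)-\exp\{-Kmne^{-\lambda s}\}\big|\to0$$

*as $m,n\to\infty$ with $\ln n/\ln m\to\rho$. The constants are given in (10).*

For the corner regime, suppose that $\rho_+<\infty$ and add the condition

**[C₃]** *Every row of $F$ has a positive entry.*

Let $\theta_1$ be the positive root of $\mathbb E\varphi_\theta(X)=0$. For $\theta\in[\theta_0,\theta_1)$, let $\kappa=\kappa(\theta)$ be the positive root of $\mathbb Ee^{\kappa\varphi_\theta(X)}=1$, and put

$$\alpha(x):=\mu(x)e^{\kappa\varphi_\theta(x)},\qquad \widetilde Q(x,y):=\alpha(x)\nu(y)e^{\theta F(x,y)-\varphi_\theta(x)}.$$

Denote by $\bar F$ and $\bar\varphi$ the means of $F$ and $\varphi_\theta$ under $\widetilde Q$, and set

$$\rho(\theta):=\frac{\theta\bar F-\bar\varphi}{\kappa\bar\varphi}=\frac{D(\widetilde Q\|\alpha\times\nu)}{D(\alpha\|\mu)}.\tag{4}$$

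A random variable is *arithmetic* if its values lie in $c\mathbb Z$ for some $c>0$.

**Lemma 1.** *These quantities are well defined, $\theta_1>\theta_0$, and $\kappa(\theta)<1$ for $\theta>\theta_0$. Every $\rho>\rho_+$ equals $\rho(\theta)$ for some $\theta\in(\theta_0,\theta_1)$. The variable $\varphi_\theta(X)$ is arithmetic for at most countably many such $\theta$.*

**Theorem 2.** *Assume [C₃], let $\rho=\rho(\theta)>\rho_+$ with $\theta\in(\theta_0,\theta_1)$, and suppose that $\varphi_\theta(X)$ is not arithmetic. There is a $\widetilde K\in(0,\infty)$ such that*

$$\sup_{s\in\mathbb Z}\Big|\mathbb P(M^0_{m,n}<s)-\exp\Big\{-\widetilde K\,m\Big(\frac{ne^{-\theta s}}{\sqrt{\ln m}}\Big)^{\kappa}\Big\}\Big|\to0$$

*as $m\to\infty$ with $\ln n=\rho\ln m+o(\sqrt{\ln m})$. In particular,*

$$M^0_{m,n}=\theta^{-1}\big(\kappa^{-1}\ln m+\ln n-\tfrac12\ln\ln m\big)+O_{\mathbb P}(1).$$

The case $\rho<\rho_-$ follows by exchanging the two sequences.

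**Remark 1.** Condition (3) covers the affine costs $w(a)=g+\delta a$ with integers $g\ge0$, $\delta\ge1$ and $g+\delta>\Delta$. Thus it suffices that the opening cost be large, whatever the extension cost.

**Remark 2.** In Theorem 2 the maximum is produced by a bounded number of exceptional segments of $X$. Against such a segment, the tilted score has spread of order $\sqrt s$ but must land near $s$. This gives the factor $(\ln m)^{-1/2}$. The weights of the segments have tail index $\kappa$, which gives the power $\kappa$. The change of regime resembles freezing in Derrida's generalized random energy model [9].

**Remark 3.** We do not compute $\Delta$, so Theorem 1 does not certify any particular software setting. Small gap costs, and gapped alignments in the corner regime, remain open. For gapless alignments, we do not treat $\rho=\rho_\pm$ or the countably many arithmetic cases.

## 3. Proofs

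We begin with some conventions.

- $|\omega|$ is the number of sites of $\omega$. Two alignments *meet* if they share a site, and are *disjoint* otherwise.
- Under $\mathbb P^\omega_\theta$, the pairs $(X_i,Y_j)$, $(i,j)\in\omega$, are i.i.d. with law $Q_\theta$. All other variables are unchanged.
- $c,C$ are positive constants that may vary from line to line. In Lemmas 2–5 they do not depend on $w$.
- $o_\Delta(1)$ tends to $0$ as $\Delta\to\infty$, uniformly over costs satisfying (3).

We use four standard facts.

**(a)** For probability laws $P,P'$ one has $\mathbb E_Pf\le D(P\|P')+\ln\mathbb E_{P'}e^f$.

**(b)** If $W$ is a function of $N$ independent variables, and changing one of them changes $W$ by at most $C$, then $\mathbb Ee^{t(W-\mathbb EW)}\le e^{t^2C^2N/8}$ [14].

**(c)** Let $N$ be a finite sum of indicators $\chi_p$, each independent of the family $\{\chi_{p'}:p'\notin\mathcal N_p\}$, where $p\in\mathcal N_p$. Then [2]

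$$|\mathbb P(N=0)-e^{-\mathbb EN}|\le b_1+b_2,\qquad b_1:=\sum_p\sum_{p'\in\mathcal N_p}\mathbb E\chi_p\,\mathbb E\chi_{p'},\quad b_2:=\sum_p\sum_{p'\in\mathcal N_p\setminus\{p\}}\mathbb E\chi_p\chi_{p'}.$$

**(d)** For a random walk with finite positive mean step, the expected number of visits to $[x,x+1]$ is bounded in $x$. If the step is not arithmetic, the expected number of visits to $[x,x+l]$ tends to $l$ divided by the mean step as $x\to\infty$ (Blackwell's theorem).

*Proof of Lemma 1.* The function $\mathbb E\varphi_\theta(X)$ is convex, vanishes at $0$ with negative slope, and tends to infinity by [C₃]. So $\theta_1$ exists. As $H_1>0$, the function $\varphi_{\theta_0}=\ln(Q_1/\mu)$ is not constant, and Jensen's inequality gives $\mathbb E\varphi_{\theta_0}(X)<0$. Thus $\theta_1>\theta_0$.

For $\theta\in[\theta_0,\theta_1)$, the convex function $\kappa\mapsto\mathbb Ee^{\kappa\varphi_\theta(X)}$ has negative slope at $0$ and equals $\psi(\theta)\ge1$ at $1$. Hence $\kappa(\theta)\in(0,1]$ exists, is continuous, and equals $1$ only at $\theta_0$. Also $\rho(\theta_0)=\rho_+$.

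Since $\psi(\theta_1)>1$, the centred variable $\varphi_{\theta_1}(X)$ is non-zero. Therefore $\kappa(\theta)\to0$ as $\theta\uparrow\theta_1$. The last denominator in (4) then tends to $0$, while the numerator has a positive limit by [C₂]. So $\rho(\theta)\to\infty$.

Finally, $\varphi_\theta$ takes both signs. If it is arithmetic, then $l\varphi_\theta(x)+l'\varphi_\theta(x')=0$ for some positive integers $l,l'$ and letters $x,x'$ with $\varphi_\theta(x)<0$. Row $x$ is non-constant by [C₃], so the left side is strictly convex in $\theta$ and has at most one positive zero. Lemma 1 is proved.

The next lemma says that a tilted alignment is unlikely to be beaten by a disjoint one.

**Lemma 2.** *There are $t\in(0,\theta_0/8]$, $\varepsilon_0\in(0,\theta_0/4]$ and $c_0>0$ such that, for $|\theta-\theta_0|\le\varepsilon_0$ and disjoint, possibly empty, alignments $\omega,\omega'$,*

$$\mathbb E^\omega_\theta\, e^{t(T(\omega')-T(\omega))}\le e^{-c_0(|\omega|+|\omega'|)}.$$

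*Proof.* First let $\theta=\theta_0$. The two letters at a site of $\omega'$ are independent under $\mathbb P_\theta^\omega$, with laws $\mu'\in\{\mu,Q_1\}$ and $\nu'\in\{\nu,Q_2\}$. By (a), the mean of $\theta_0F$ at that site is at most $D(\mu'\|\mu)+D(\nu'\|\nu)$.

Each row and each column of $\omega$ is used at most once by $\omega'$. Let $n_0\ge|\omega'|-2|\omega|$ be the number of sites of $\omega'$ that use neither. Then

$$\theta_0\,\mathbb E^\omega_{\theta_0}\big(T(\omega')-T(\omega)\big)\le(H_1+H_2-H)|\omega|+n_0\theta_0\mathbb EF\le-c(|\omega|+|\omega'|).$$

The mean of each summand is continuous in $\theta$, so such a bound persists near $\theta_0$.

The difference $T(\omega')-T(\omega)$ depends on $|\omega|$ independent pairs and at most $2|\omega'|$ further independent letters. Each of them affects at most three summands. Now apply (b) with $t$ small. Lemma 2 is proved.

For $v>0$ put $\epsilon(v):=\big(1+\sum_{a\ge1}e^{-v(\Delta+a)}\big)^2-1=o_\Delta(1)$. Summing over alignments with a given first (or last) site gives

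$$\sum_{|\omega|=k}e^{-v\Gamma(\omega)}\le(1+\epsilon(v))^{k-1}.\tag{5}$$

The single gapless alignment contributes $1$ to this sum.

To break ties, attach independent uniform variables $\xi_p\in(0,1)$ to the sites. We compare alignments by the lexicographic order of $(S(\omega),\sum_{p\in\omega}\xi_p)$. Almost surely there are no ties. An alignment in $\mathbb Z^2$ is a *peak* if it is better than every other alignment that meets it. Distinct peaks are disjoint.

Fix $\omega=\{p_1,\dots,p_k\}$. For $0\le a<b\le k+1$, let $\omega_{ab}$ consist of the sites $p_l$ with $a\le l\le b$, and put $\Gamma_{ab}:=\Gamma(\omega_{ab})$. The indices $0$ and $k+1$ stand for free ends.

For $(a,b)\ne(0,k+1)$, a *detour* on $(a,b)$ is an alignment $\omega'\neq\omega_{ab}$ that starts at $p_a$ if $a\ge1$, ends at $p_b$ if $b\le k$, and has no other site in common with $\omega$. Let $B_{ab}$ be the event that some detour on $(a,b)$ is better than $\omega_{ab}$, and set $B_{0,k+1}:=\varnothing$.

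The event $B_{ab}$ depends only on variables in the rows and columns strictly between those of $p_a$ and $p_b$, with no restriction on the side of a free end. Cutting a competitor at its common sites with $\omega$ shows that

$$\mathbf 1\{\omega\text{ is a peak}\}=\prod_{a<b}(1-\mathbf 1_{B_{ab}}).\tag{6}$$

We call $(a,b)$ *inner* if $1\le a<b\le k$.

**Lemma 3.** *For large $\Delta$ and $|\theta-\theta_0|\le\varepsilon_0$,*

$$\mathbb P_\theta^\omega(B_{ab})\le\gamma_{ab}^2\,e^{2t\Gamma_{ab}-c_0(b-a)},$$

*where $\gamma_{ab}=o_\Delta(1)$ uniformly for inner pairs, and $\gamma_{ab}=C$ otherwise.*

*Proof.* Bound $\mathbf 1_{B_{ab}}$ by $\sum_{\omega'}e^{t(S(\omega')-S(\omega_{ab}))}$, and apply Lemma 2 after removing the common end sites. A detour with $j+1$ sites retains at least $j-1$ of them. By (5),

$$\mathbb P_\theta^\omega(B_{ab})\le e^{t\Gamma_{ab}-c_0(b-a-1)}\sum_{j\ge0}e^{-c_0(j-1)}(1+\epsilon(t))^j.$$

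The sum is bounded, and the detours that have gaps contribute $o_\Delta(1)$ to it.

Let $(a,b)$ be inner. If $\Gamma_{ab}=0$, every detour has a gap. Otherwise $\Gamma_{ab}\ge\Delta$, and so $e^{t\Gamma_{ab}}\le e^{-t\Delta}e^{2t\Gamma_{ab}}$. Lemma 3 is proved.

Now view the pairs $(a,b)$ as edges, and say that $(a,b)$ *covers* $l$ if $a<l<b$. Put

$$J_{ab}:=\sum_{\mathcal G}\prod_{e\in\mathcal G}(-\mathbf 1_{B_e}),$$

where $\mathcal G$ runs over the sets of edges within $[a,b]$ that cover every integer strictly between $a$ and $b$. In particular, $J_{a,a+1}=1-\mathbf 1_{B_{a,a+1}}$. Expanding (6) and grouping the terms by their uncovered points, we get

$$\mathbf 1\{\omega\text{ is a peak}\}=J_{0,k+1}+\sum_{r\ge1}\ \sum_{1\le l_1<\dots<l_r\le k}J_{0l_1}J_{l_1l_2}\cdots J_{l_r,k+1}.\tag{7}$$

**Lemma 4.** *For large $\Delta$ and $|\theta-\theta_0|\le\varepsilon_0$,*

$$\mathbb E_\theta^\omega\big|J_{ab}-\mathbf 1\{b=a+1\}\big|\le\gamma'_{ab}\,e^{2t\Gamma_{ab}-c_0(b-a)/4},$$

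*where $\gamma'_{ab}=o_\Delta(1)$ uniformly for inner pairs, and $\gamma'_{ab}=C$ otherwise.*

*Proof.* For $b=a+1$ this follows from Lemma 3, so let $b\ge a+2$. To each $\mathcal G$ assign its *lace*, as follows. The first edge $(a_1,b_1)$ is the longest edge of $\mathcal G$ starting at $a$. While $b_i<b$, let $b_{i+1}$ be the largest right end of an edge starting before $b_i$, and let $a_{i+1}$ be the smallest left end of an edge ending at $b_{i+1}$. Then $a_{i+1}<b_i\le a_{i+2}$.

The sets $\mathcal G$ with a given lace $\mathcal L$ are exactly the unions of $\mathcal L$ with arbitrary subsets of a set of edges determined by $\mathcal L$ (see [5] or [18, Chapter 3]). Summing over those subsets produces factors $1-\mathbf 1_{B_e}\in[0,1]$. Hence

$$|J_{ab}|\le\sum_{\mathcal L}\prod_{e\in\mathcal L}\mathbf 1_{B_e}.$$

The events attached to the odd-numbered edges of $\mathcal L$ are independent under $\mathbb P^\omega_\theta$, and so are those attached to the even-numbered ones. Each step of $\omega_{ab}$ lies in at most two edges, and the lengths $|e|$ add up to at least $b-a$. By the Cauchy–Schwarz inequality and Lemma 3,

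$$\mathbb E^\omega_\theta|J_{ab}|\le\sum_{\mathcal L}\prod_{e\in\mathcal L}\mathbb P^\omega_\theta(B_e)^{1/2}\le e^{2t\Gamma_{ab}-c_0(b-a)/4}\sum_{\mathcal L}\prod_{e\in\mathcal L}\gamma_ee^{-c_0|e|/4}.$$

Given the preceding edge, there are at most $l$ choices for an edge of length $l$. Summing over an edge therefore gives a factor $o_\Delta(1)$ if it is inner, and $C$ otherwise. Only the first and last edges can fail to be inner. Summing over the number of edges proves Lemma 4.

The main step towards Theorem 1 is the exact rate of high peaks. Let $r(s)$ be the probability that a peak with score at least $s$ starts at the origin.

**Theorem 3.** *For large $\Delta$ one has $r(s)\sim Ke^{-\lambda s}$ as $s\to\infty$ through the integers, where $K\in(0,\infty)$ and $\lambda=\theta_0+o_\Delta(1)$.*

*Proof.* Put $\hat\psi(z):=\mathbb Ez^{F(X,Y)}$. By [C₁], the only zero of $1-\hat\psi$ on the circle $|z|=e^{\theta_0}$ is $e^{\theta_0}$, and it is simple. Choose $\varepsilon_1\le\varepsilon_0$ so small that there is no other zero in the annulus $|\ln|z|-\theta_0|\le\varepsilon_1$, and that $\psi(\ln|z|)\le e^{c_0/8}$ there.

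Write $F_l$ for the value of $F$ at $p_l$, and $k=|\omega|$. Define

$$\Pi(z):=\sum_{k\ge2}\mathbb E\,z^{S(\omega)-F_1-F_k}J_{1k},\qquad \Pi_0(z):=\sum\mathbb E\,z^{S(\omega)}J_{0,k+1},$$

$$\Pi_-(z):=\sum\mathbb E\,z^{S(\omega)-F_k}J_{0k},\qquad \Pi_+(z):=\sum\mathbb E\,z^{S(\omega)-F_1}J_{1,k+1}.$$

All the sums are over alignments starting at the origin.

Let $\theta=\ln|z|$. After a change of measure, the modulus of a term is at most $C\psi(\theta)^ke^{-\theta\Gamma(\omega)}\mathbb E^\omega_\theta|J|$. Since $\theta-2t\ge\theta_0/2$, Lemma 4 and (5) show that the four series converge absolutely and uniformly on the annulus, and that

$$\Pi(z)=1+o_\Delta(1).\tag{8}$$

The term $1$ comes from the gapless alignment with $k=2$. The corresponding series of absolute values is also $1+o_\Delta(1)$.

The factors in (7) depend on disjoint sets of rows and columns, and none involves the letters at $p_{l_1},\dots,p_{l_r}$. So, on the inner boundary circle,

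$$G(z):=\sum_\omega\mathbb E\big[z^{S(\omega)};\ \omega\text{ is a peak}\big]=\Pi_0(z)+\frac{\Pi_-(z)\hat\psi(z)\Pi_+(z)}{1-\hat\psi(z)\Pi(z)}.\tag{9}$$

The rearrangement is justified because $\psi(\theta_0-\varepsilon_1)(1+o_\Delta(1))<1$.

By (8) and Rouché's theorem, the denominator has exactly one zero in the annulus. It is simple, it is real by symmetry, and it tends to $e^{\theta_0}$ as $\Delta\to\infty$.

At most one peak starts at the origin. Thus the Laurent coefficient of $z^s$ in $G$ is $r(s)-r(s+1)$. Moving the contour to the outer circle and summing over scores, we obtain $r(s)=Ke^{-\lambda s}+O(e^{-(\theta_0+\varepsilon_1)s})$, where

$$\hat\psi(e^\lambda)\Pi(e^\lambda)=1,\qquad K=\frac{\Pi_-(z)\hat\psi(z)\Pi_+(z)}{(z-1)(\hat\psi\Pi)'(z)}\bigg|_{z=e^\lambda}.\tag{10}$$

It remains to show that $K>0$. As $\Delta\to\infty$, the derivative in (10) tends to $\hat\psi'(e^{\theta_0})>0$. In $\Pi_-(e^\lambda)$, the alignments with gaps contribute $o_\Delta(1)$. For a fixed gapless $\omega$, the proof of Lemma 3 shows that some detour with a gap is better with probability $o_\Delta(1)$. By dominated convergence, we may therefore compute the limit of $\Pi_-(e^\lambda)$ at $z=e^{\theta_0}$, using only gapless alignments and detours.

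In that case no inner event occurs, and

$$J_{01}=1-\mathbf 1_{B_{01}},\qquad J_{0k}=-\mathbf 1_{B_{0k}}\prod_{b<k}(1-\mathbf 1_{B_{0b}}),\quad k\ge2.$$

The series telescopes to the probability that no $B_{0b}$ occurs. This is the probability that a walk with steps $F$ under $\mu\times\nu$ stays negative while an independent walk with steps $F$ under $Q$ stays non-negative. It is positive, because the two drifts are negative and positive respectively. The same argument applies to $\Pi_+$. Theorem 3 is proved.

Next we localize high alignments in a quadrant. Put $u:=\theta_0s$, $L_1:=\ln(Q_1/\mu)$ and $L_2:=\ln(Q_2/\nu)$. Let $L_1(\omega)$ and $L_2(\omega)$ be the sums of $L_1(X_i)$ and $L_2(Y_j)$ over the sites of $\omega$.

Fix $\eta\in(0,1/\theta_0)$. We call $\omega$ *short* if $|\omega|\le C_0s$ and $\Gamma(\omega)\le\eta u$. We call it *regular* if it is short and

$$S(\omega)\ge s,\qquad L_i(\omega)\le(q_i+\eta)u,\quad i=1,2.$$

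It is *irregular* if $S(\omega)\ge s$ but it is not regular.

**Lemma 5.** *There are $C_0,\eta'>0$ such that, for large $\Delta$, the expected number of irregular alignments through a given site is at most $Ce^{-(1+\eta')u}$.*

*Proof.* Let $\theta>g\ge0$ and $v,l\ge0$ satisfy $e^l\,\mathbb Ee^{\theta F+vL_i}<1$. By (5), the sum of

$$\mathbb E\exp\{\theta S(\omega)+vL_i(\omega)+g\Gamma(\omega)+l|\omega|\}$$

over alignments through a given site is bounded for large $\Delta$. We apply Markov's inequality three times, setting unmentioned parameters to zero.

For $|\omega|>C_0s$, take $\theta=\theta_0/2$, a small $l>0$ and $C_0=\theta_0/l$. The bound is $Ce^{-3u/2}$.

For $\Gamma(\omega)>\eta u$, take $\theta=\theta_0(1-\eta\theta_0/4)$ and $g=\theta_0/2$. The bound is $Ce^{-(1+\eta\theta_0/4)u}$.

For $L_i(\omega)>(q_i+\eta)u$, take $\theta=\theta_0(1-v(q_i+\eta/2))$. The derivative of $\mathbb Ee^{\theta F+vL_i}$ at $v=0$ is $-\eta H/2$, so a small $v>0$ is admissible. The bound is $Ce^{-(1+v\eta/2)u}$. Lemma 5 is proved.

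*Proof of Theorem 1.* By monotonicity in $s$, it suffices to take $s=\lambda^{-1}\ln(mn)+O(1)$.

Let $\omega,\omega'$ be disjoint. A score of at least $s$ needs at least $s/\max F$ sites. Changing measure along the alignment with the smaller value of $T$ and applying Lemma 2, we get

$$\mathbb P(T(\omega)\ge s,\ T(\omega')\ge s)\le2e^{-(1+c_1)u},\qquad c_1:=\frac{2c_0}{\theta_0\max F}.\tag{11}$$

Choose $\eta<\min(c_1/3,1/\theta_0)$ so that $q_1+5\eta<1/(1+\rho)$ and $q_2+5\eta<\rho/(1+\rho)$. Then take $\Delta$ so large that $\lambda\le\theta_0(1+\min(\eta,\eta')/2)$. For large $m$,

$$mn\le Ce^{(1+\min(\eta,\eta')/2)u},\qquad n\le(mn)^{1-q_1-5\eta},\qquad m\le(mn)^{1-q_2-5\eta}.\tag{12}$$

A short alignment spans at most $C_1s$ rows and columns. By (5) with $v=1/2$, at most $e^{\eta u}$ short alignments start at a given site, provided $\Delta$ and $s$ are large. Each is regular with probability at most $e^{-u}$.

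Let $\chi_p$ indicate that some regular alignment starts at $p$ and is better than all other regular alignments meeting it. Let $N$ be the sum of the $\chi_p$ over the box $[1,m]\times[1,n]$.

*Evaluating $\mathbb EN$.* Unless an irregular alignment passes within distance $C_1s$ of $p$, the variable $\chi_p$ indicates that a peak of score at least $s$ starts at $p$. By Lemma 5 and Theorem 3, $\mathbb EN\sim Kmne^{-\lambda s}$.

*Comparing the events.* The events $\{M_{m,n}\ge s\}$ and $\{N\ge1\}$ coincide unless an irregular alignment meets the box, or a regular one comes within distance $2C_1s$ of its boundary. By (12), these exceptions have probability at most

$$Cmn\,e^{-(1+\eta')u}+Cs(m+n)e^{\eta u-u}\to0.$$

*Bounding $b_1$ and $b_2$.* In (c), let $\mathcal N_p$ consist of the sites whose row or column is within $4C_1s$ of that of $p$. Then $b_1\le Cs(m+n)/(mn)\to0$.

If $\chi_p=\chi_{p'}=1$ with $p\ne p'$, the two alignments are disjoint. By (11), the pairs that are close in both coordinates contribute at most

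$$Cs^2mn\,e^{2\eta u-(1+c_1)u}\to0.$$

If only the rows are close, the alignments $\omega,\omega'$ use different columns and are conditionally independent given the sequence $X$. Since $\mathbb Ee^{\theta_0F(x,Y)}=e^{L_1(x)}$, one has $\mathbb P(T(\omega')\ge s\mid X)\le e^{-u+L_1(\omega')}$. Thus, for every $X$,

$$\mathbb P(\omega'\text{ is regular}\mid X)\le e^{-(1-q_1-\eta)u}.$$

By (12), these pairs contribute at most

$$Cs\,mn^2e^{2\eta u}e^{-(2-q_1-\eta)u}\le Cse^{-\eta u}\to0.$$

Pairs with close columns are symmetric. Now (c) completes the proof of Theorem 1.

We turn to the corner regime, where all alignments are gapless. Write $\varphi:=\varphi_\theta$, $h:=\kappa^{-1}\ln m$ and $k_0:=h/\bar\varphi$. For a segment $I$ of integers, let

$$\Phi(I):=\sum_{l\in I}\varphi(X_l),\qquad T(I):=\sum_{l\in I}F(X_l,Y_l).$$

We abbreviate $\Phi_k:=\Phi(0,k]$ and $T_k:=T(0,k]$. Under $\widetilde{\mathbb P}$, the pairs $(X_l,Y_l)$ are i.i.d. with law $\widetilde Q$.

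By monotonicity and passing to subsequences, we may assume that

$$ne^{h-\theta s}h^{-1/2}\to y\in(0,\infty).\tag{13}$$

By (4), it follows that $s=k_0\bar F+o(\sqrt h)$. Every $y>0$ arises in this way for a suitable admissible sequence $n$.

**Lemma 6.** *For every real $A$ and all large $m$,*

$$mn\sum_k\mathbb P(T_k\ge s,\ \Phi_k<h-A)\le Cye^{-(1-\kappa)A}.$$

*Proof.* On the first $k$ pairs, $d\mathbb P/d\widetilde{\mathbb P}=e^{-\theta T_k+(1-\kappa)\Phi_k}$. Its level lines bound the auxiliary half-planes for the quadrant (2).

Fix a letter $x_0$ whose row of $F$ is non-constant. Except with $\widetilde{\mathbb P}$-probability $e^{-ck}$, it occurs at least $\alpha(x_0)k/2$ times among $X_1,\dots,X_k$. In that case every atom of the conditional law of $T_k$ given $X$ is at most $Ck^{-1/2}$. Since $T_k\ge s$ forces $k\ge cs$, fact (d) gives

$$\sum_k\widetilde{\mathbb P}(T_k=s',\ \Phi_k\in[x,x+1])\le Ch^{-1/2},\qquad s'\ge s,\ x\in\mathbb R.$$

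Sum over the unit cells of the quadrant. The density decays geometrically away from the corner in both directions, so the total is at most $Ch^{-1/2}e^{-\theta s+(1-\kappa)(h-A)}$. As $m=e^{\kappa h}$, Lemma 6 follows from (13).

Let $d\ge1$ be the greatest common divisor of the differences $F(x,y')-F(x,y'')$. Put $f(x):=\widetilde{\mathbb E}(F\mid X=x)$ and

$$\zeta_k:=(T_k-s)\bmod d,\qquad Z_k:=k_0^{-1/2}\Big(\sum_{l\le k}f(X_l)-s\Big).$$

Both variables are functions of $X$ alone.

**Lemma 7.** *On any bounded interval of the first coordinate, the measures $\sum_k\widetilde{\mathbb P}\big((\Phi_k-h,\zeta_k,Z_k)\in\cdot\big)$ converge weakly to the product of $\bar\varphi^{-1}d\tau$, the uniform law on $\mathbb Z/d\mathbb Z$, and a centred, possibly degenerate, normal law. Terms with $|k-k_0|>h^{2/3}$, and words whose letter frequencies differ from $\alpha$ by more than $h^{-1/4}$, have vanishing mass.*

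*Proof.* The last assertion follows from Hoeffding's inequality. When $\Phi_k-h$ is bounded,

$$Z_k=k_0^{-1/2}\sum_{l\le k}\big(f-\bar F\varphi/\bar\varphi\big)(X_l)+o(1),$$

and the summands are centred. By Hoeffding's inequality again, outside a set of vanishing mass we may stop this sum at $k_1:=\lfloor k_0-h^{2/3}\rfloor$, with an error $o(1)$. The stopped sum is asymptotically normal, and $h-\Phi_{k_1}\to\infty$ in probability.

Condition on the first $k_1$ letters. By [C₁], $\zeta_k$ is an irreducible walk on $\mathbb Z/d\mathbb Z$. The values of $\Phi_k$ at its visits to a given class form a delayed random walk with mean step $d\bar\varphi$. That step is not arithmetic, because the group generated by its values contains every $d\varphi(x)$. Fact (d) and bounded convergence prove Lemma 7.

*Proof of Theorem 2.* Fix $A$, and call a segment $I$ *high* if $\Phi(I)\ge h-A$. Let $M_A$ be the best score of an alignment in the box whose rows form a high segment.

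*Discarding the points far from the corner.* By Lemma 6,

$$\mathbb P(M_A<s\le M^0_{m,n})\le Cye^{-(1-\kappa)A}.\tag{14}$$

Since $e^{\kappa\Phi_k}$ is a martingale, the maximal inequality gives

$$\mathbb P\big(\Phi(I)\ge h+A'\text{ for some }I\subset[1,m]\big)\le e^{-\kappa A'}.\tag{15}$$

Split $[1,m]$ into blocks of length $\ell:=\lfloor h^2\rfloor$ and a remainder. Let $\Omega$ be the event that every high segment in $[1,m]$ has $\Phi\le h+\ln h$, has length within $h^{2/3}$ of $k_0$, and lies inside one block.

Then $\mathbb P(\Omega)\to1$. The first requirement follows from (15). The second follows by changing the law of the letters to $\alpha$ and using Hoeffding's inequality. For the third, the same change of measure and (d) show that the expected number of high segments starting at a given place is at most $Ce^{\kappa A}/m$. The proportion of places within $2k_0$ of a block boundary, or in the remainder, tends to zero.

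*Averaging over the second sequence.* For a block $\beta$, let $E_{\beta,j}$ be the event that $\sum_{l\in I}F(X_l,Y_{l+j})\ge s$ for some high $I\subset\beta$. Put

$$\pi_\beta:=\mathbb P(E_{\beta,0}\mid X),\qquad \Lambda:=n\sum_\beta\pi_\beta.$$

By (15) and Lemma 6 with $A=-A'$, the variable $\Lambda$ is tight.

On $\Omega$, the event $\{M_A\ge s\}$ contains the union of the $E_{\beta,j}$ with $\beta+j\subset[1,n]$. It is contained in the union of those with $\beta+j$ meeting $[1,n]$. Each union has $n+O(\ell)$ terms per block. We apply (c) to each, conditionally on $X$, taking two events as neighbours when their windows $\beta+j$ overlap. Then $b_1\le C\ell\Lambda^2/n\to0$ in probability.

On $\Omega$, the term $b_2$ is at most the conditional expected number of pairs of disjoint alignments $\omega,\omega'$ with the following properties. Their lengths are $k_0+O(h^{2/3})$, their columns are within $2\ell$ of each other, and both satisfy

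$$T\ge s,\qquad h-A\le\Phi\le h+\ln h.$$

Change the law of the pairs along $\omega$ to $\widetilde Q$. On the event just described, this costs a factor at most $h^C/(mn)$. If the rows of $\omega'$ are disjoint from those of $\omega$, also change their letters to the law $\alpha$. This costs a further factor at most $C/m$. There are at most $mnh^C$ pairs with overlapping rows, and at most $m^2nh^C$ others. So it suffices to bound by $e^{-ch}$ the new probability that

$$\theta T(\omega')-\Phi(\omega')\ge\theta s-h-\ln h=(1+o(1))\,k_0D(\widetilde Q\|\alpha\times\nu).\tag{16}$$

The two letters at each site of $\omega'$ are still independent. At most $|\omega|$ of its $Y$-letters have the law $\widetilde Q_2$, the second marginal of $\widetilde Q$, and the others have the law $\nu$. Apply (a) with the $X$-letter fixed. The mean of the left side of (16) is then at most $|\omega|D(\widetilde Q_2\|\nu)$. By [C₂],

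$$D(\widetilde Q\|\alpha\times\nu)-D(\widetilde Q_2\|\nu)=D(\widetilde Q\|\alpha\times\widetilde Q_2)>0.$$

So (b) gives the required bound, and $b_2\to0$ in probability.

The blocks are independent and identically distributed. We conclude that

$$\mathbb P(M_A<s)=\mathbb Ee^{-\Lambda}+o(1)=\exp\Big\{-\frac m\ell\,\mathbb E(1-e^{-n\pi_\beta})\Big\}+o(1).\tag{17}$$

*Integrating near the corner.* As in the analysis of maximal segmental sums [11], we decompose according to the best segment. The *anchor* of $\beta$ is its segment with the largest $\Phi$, with ties broken by the lexicographic order of the ends. Note that $\pi_\beta=0$ unless the anchor is high.

Let $\mathbb P^I$ give the law $\alpha$ to the $X$-letters in $I$, and put $\tau:=\Phi(I)-h$. Then

$$\frac m\ell\,\mathbb E(1-e^{-n\pi_\beta})=\frac1\ell\sum_{I\subset\beta}\mathbb E^I\big[e^{-\kappa\tau}(1-e^{-n\pi_\beta});\ \tau\ge-A,\ I\text{ is the anchor}\big].\tag{18}$$

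By (d), the sum over segments with a given left end is bounded, and its part with $\tau>A'$ is at most $Ce^{-\kappa A'}$. Left ends within $3k_0$ of the boundary of $\beta$ may therefore be neglected.

Fix any other left end, and shift it so that $I=(0,k]$. By the *mass* of an event we mean the sum over $k$ of the $\mathbb P^I$-probabilities of its intersection with $\{-A\le\tau\le A'\}$.

We claim that the mass of the event that some high segment $(i,k+j]\subset\beta$ has $\max(|i|,|j|)>R$ tends to $0$ as $m\to\infty$ and then $R\to\infty$. Segments disjoint from $I$ contribute $O(\ell/m)$. For the other segments,

$$\Phi(i,k+j]=h+\tau+U_i+V_j,\qquad U_i:=\Phi(i,k]-\Phi(I),\quad V_j:=\Phi(0,k+j]-\Phi(I).$$

Both $U$ and $V$ are random walks with negative drift in each direction away from the index $0$.

If such a segment is high and $|i|>R$, then for any $R'$ either $V_j>R'$ or $U_i\ge-A-A'-R'$. The mass of each of these events is at most $C$ times the probability of the corresponding event for the infinite walk. Outside $I$, this follows from independence and (d). Inside $I$, use the strong Markov property and (d), after reversing the order of the letters in the case of $V$. These probabilities are small when first $R'$ and then $R$ are large. The case $|j|>R$ is symmetric, and the claim follows.

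Off this exceptional event, only the segments with $|i|,|j|\le R$ matter. The anchor condition becomes an event $\mathcal E_R$ determined by the $4R$ letters of $X$ in $(-R,R]$ and $(k-R,k+R]$. Moreover,

$$\pi_\beta=\mathbb P\big(T(R,k-R]+W\ge s\mid X\big),$$

where

$$W:=\max\big\{T(i,R]+T(k-R,k+j]:\ |i|,|j|\le R,\ U_i+V_j\ge-(A+\tau)\big\}.$$

The variable $W$ is bounded and, given $X$, independent of $T(R,k-R]$.

Let $\zeta,Z$ be the variables of Lemma 7 for the middle segment $(R,k-R]$. Put $\sigma^2:=\widetilde{\mathbb E}\operatorname{Var}_{\widetilde Q}(F\mid X)>0$. Given $X$, the middle sum has independent terms drawn from finitely many lattice laws. By Lemma 7, we may assume that their frequencies tend to $\alpha$. The local limit theorem for such sums [16, Chapter VII] gives, uniformly in $l\equiv\zeta\pmod d$,

$$\widetilde{\mathbb P}\big(T(R,k-R]=s+l\mid X\big)=\frac{d}{\sqrt{2\pi\sigma^2k_0}}\Big(e^{-(Z-l/\sqrt{k_0})^2/(2\sigma^2)}+o(1)\Big).$$

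The corresponding $\mathbb P$-probability is obtained by multiplying by $e^{\Phi(R,k-R]-\theta(s+l)}$. Summing over $l$ and using (13), we find that

$$n\pi_\beta=ye^\tau\,\Xi_R(A+\tau)\,e^{-Z^2/(2\sigma^2)}+o(1),$$

where

$$\Xi_R(A+\tau):=\frac{d\sqrt{\bar\varphi}}{\sqrt{2\pi\sigma^2}}\,e^{-\Phi(0,R]-\Phi(k-R,k]}\ \mathbb E\Big[\sum_{l\ge-W,\ l\equiv\zeta}e^{-\theta l}\ \Big|\ X\Big].$$

Besides $\zeta$ and the $4R$ boundary letters, $\Xi_R$ depends only on $A+\tau$. It is a non-decreasing step function of that quantity. Taking $i=j=0$ in the definition of $W$ shows that $\Xi_R\ge c>0$, uniformly in $R$.

Apply Lemma 7 conditionally on the boundary letters, and then let $R$ and $A'$ grow. The expression (18) does not depend on these two parameters, and the errors above tend to zero. Hence the following limit exists, and (18) converges to it:

$$\Psi_A(y):=\lim_{R\to\infty}\frac1{\bar\varphi}\int_{-A}^\infty e^{-\kappa\tau}\,\mathbb E\Big[1-\exp\big\{-ye^\tau\Xi_R(A+\tau)e^{-Z^2/(2\sigma^2)}\big\};\ \mathcal E_R\Big]d\tau.\tag{19}$$

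Here $\zeta$, $Z$ and the boundary letters are independent. The first two have the limit laws of Lemma 7. The letters have law $\alpha$ inside the anchor and $\mu$ outside it.

*Letting $A\to\infty$.* The probability of $\mathcal E_R$ is at least the probability that four independent walks with negative drift stay negative. So $\Psi_A(y)>0$.

By (19), $\Psi_A(y)$ increases with $A$, and a shift of $\tau$ gives $\Psi_A(ye^v)=e^{\kappa v}\Psi_{A-v}(y)$. Therefore $\lim_A\Psi_A(y)=K'y^\kappa$ for some $K'\in(0,\infty]$. By (14) and (17),

$$\mathbb P(M^0_{m,n}<s)\to e^{-K'y^\kappa}.$$

Finally, (15) and Lemma 6 give $\mathbb P(M^0_{m,n}\ge s)\le e^{-\kappa A'}+Cye^{(1-\kappa)A'}$. This is below $1/2$ for large $A'$ and small $y$, so $K'<\infty$. In view of (13), Theorem 2 is proved, with $\widetilde K=\kappa^{\kappa/2}K'$.

## 4. A Numerical Example

The values in this section come from the formulas of Section 2, not from simulation. Let $\mathcal A=\{0,1\}$, $\mu=(3/4,1/4)$ and $\nu=(1/4,3/4)$, and score $+1$ for a match and $-1$ for a mismatch. Conditions [C₁]–[C₃] hold, and

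$$\theta_0=\ln\tfrac53\approx0.511,\qquad H\approx0.1277,\qquad H_1=H_2\approx0.0247.$$

Thus $\rho_-\approx0.24$ and $\rho_+\approx4.16$. In particular, Theorem 1 applies to sequences of equal length.

For the corner regime take $\theta=\ln(7/4)$. The values of $e^{\varphi_\theta}$ are $97/112$ and $163/112$. Since $97$ and $163$ are prime, $\varphi_\theta(X)$ is not arithmetic. One finds $\kappa\approx0.532$ and $\rho(\theta)\approx16.3$.

For $n=\lfloor m^{\rho(\theta)}\rfloor$, Theorem 2 centres the score at about $32.5\ln m-0.89\ln\ln m$, with Gumbel rate $\kappa\theta\approx0.30$. Formula (1) would give about $33.9\ln m$, with rate $0.51$. So, outside its range of validity, it misstates both the location and the scale.
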